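# The exact cost of trapping a random walk in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk in an i.i.d. uniformly elliptic environment on $\mathbb Z^d$, $d\ge2$, satisfying Sznitman's condition (T). We prove that the annealed probability of a slowdown is at most $\exp(-c\log^d n)$. This matches the classical lower bound for nestling walks. For those walks we prove more: the probability is $\exp(-(I+o(1))\log^d n)$, where $I$ is given by a variational formula. The same formula determines the quenched slowdown asymptotics. With no ballisticity assumption, it also determines the annealed and quenched survival asymptotics in the soft obstacle model of Gantert, Popov and Vachkovskaia.

## 1. Introduction

### 1.1 The models

Let $d\ge2$. Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, and $\Lambda_R=\{x\in\mathbb Z^d:\|x\|\le R\}$. Fix a finite set $\mathcal R\subset\mathbb Z^d$ containing the unit vectors $\pm e_i$.

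Each site $x$ carries a probability vector $\omega_x$ on $\mathcal R$, and possibly an obstacle. Let $\Theta$ be the set of obstacles. Under $\mathbb P$, the pairs $(\omega_x,\mathbf 1_{x\in\Theta})$ are i.i.d., and $\omega_x(\pm e_i)\ge\kappa>0$. We write $\omega$ for the whole environment.

Under the quenched law $P^x_\omega$, the walk $X$ starts at $x$ and jumps from $y$ to $y+z$ with probability $\omega_y(z)$. The annealed law is $P^x=\mathbb E P^x_\omega$. We omit $x$ when $x=0$. The nestling condition is

$$\mathbb P\Big(0\notin\Theta,\ u\cdot\sum_z z\,\omega_0(z)>0\Big)>0\quad\text{for every }u\ne0. \tag{N}$$

**The obstacle model [GPV].** Here $p=\mathbb P(0\in\Theta)\in(0,1)$. At each time $n\ge1$ with $X_n\in\Theta$, the walk is killed with a fixed probability $r_*\in(0,1]$. Let $\zeta$ be the killing time.

**The ballistic model.** Here $\Theta=\emptyset$, the steps are nearest-neighbour, and condition (T) holds. That is, for all $\ell$ in some nonempty open set of directions and all $b>0$, the annealed probability of leaving the slab $\{-bL<x\cdot\ell<L\}$ through its back decays exponentially in $L$. Condition (T) is equivalent to (T′) and to a polynomial condition [BDR, GR]. It implies $X_n/n\to v\ne0$ [S01].

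For a direction $\ell$ with $\ell\cdot v>0$, a time $n\ge1$ is a *regeneration time* if $X_k\cdot\ell<X_n\cdot\ell\le X_m\cdot\ell$ whenever $k<n\le m$. Let $\tau_1$ be the first one.

### 1.2 Previous results

For the obstacle model under (N), Gantert, Popov and Vachkovskaia [GPV] proved that $-\log P(\zeta>n)$ is of order $\log^d n$. They also bounded $P_\omega(\zeta>n)$ above and below by expressions of the form $\exp(-cn\,e^{-C\log^{1/d}n})$. They obtained matching constants only in dimension one.

Without obstacles, even the order of magnitude was open. Under (N), a ball of radius $C\log n$ with inward drifts holds the walk for time $n$. So $P(\tau_1>n)$, and the probability of a linear slowdown, are at least $\exp(-C\log^d n)$ [S00]. The best upper bounds I know have the form $\exp(-\log^\alpha n)$:

| Dimension | Range of $\alpha$ | Source |
|---|---|---|
| $d\ge2$ | $\alpha<2d/(d+1)$ | Sznitman [S01, S02] |
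| $d\ge4$ | $\alpha<d$ | Berger [B] |
| $d=3$ | $\alpha<3$ | Peretz [P] |

Berger conjectured the range $\alpha<2$ for $d=2$, where the known range was $\alpha<4/3$. None of these results reaches $\alpha=d$.

A related conjecture of Sznitman [S04] concerns the slab $\{-L^\beta\le x\cdot\ell\le L\}$, $0<\beta<1$. It says that the quenched probability of a forward exit is at most $e^{-cL^\beta}$ with $\mathbb P$-probability at most $e^{-L^\alpha}$, for every $\alpha<\beta d$ and large $L$. Drewitz and Ramírez [DR] proved this for $d\ge4$.

### 1.3 New results

**Theorem 1 (sharp order).** *In the ballistic model, let $d\ge2$ and $\ell\cdot v>0$. There are $c,C>0$ such that, for all $h>0$,*

$$\mathbb P\Big(P_\omega(X_n\cdot\ell>0\text{ for all }n\ge1)\le e^{-h}\Big)\le Ce^{-ch^d}. \tag{1}$$

*Moreover, for each $\varepsilon>0$ and all large $n$, both $P(\tau_1>n)$ and $P(|X_n-nv|>\varepsilon n)$ are at most $\exp(-c\log^d n)$.*

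Under (T), this proves both conjectures in every dimension $d\ge2$, and includes the endpoint exponents.

We next define the exact constant. Say that a positive function $u$ is *superharmonic at $y$* if $\sum_z\omega_y(z)u(y+z)\le u(y)$. Let $B$ be a lattice cube with $m^d$ sites. Let $\mathcal A(B,q,\alpha)$ be the event that $B$ has no obstacles and that some $g:B\to\mathbb R$ has these two properties:

- the oscillation of $g(y)-q\cdot y$ on $B$ is at most $\alpha m$;
- $e^g$ is superharmonic at every $y$ with $y+\mathcal R\subset B$.

The cost per site of supporting the slope $q\in\mathbb R^d$ is

$$\mathcal L(q)=\sup_{\alpha>0}\mathcal L_\alpha(q),\qquad \mathcal L_\alpha(q)=\liminf_{m\to\infty}\,-m^{-d}\log\mathbb P\big(\mathcal A(\{1,\dots,m\}^d,q,\alpha)\big).$$

Let $\mathcal S$ be the support of the law of $\omega_0$ given $0\notin\Theta$, and put

$$\mathcal K=\Big\{q:\ \min_{w\in\mathcal S}\sum_z w(z)e^{q\cdot z}\le1\Big\}.$$

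Write $\partial^-V(x)$ for the set of gradients at $x$ of $C^2$ functions touching $V$ from below at $x$. Let $\mathcal V$ be the class of Lipschitz functions $V:\mathbb R^d\to[0,1]$ such that:

- $V(0)=0$ and $\{V<1\}$ is bounded;
- $\{V<a\}$ is connected for every $a\in(0,1]$;
- $\partial^-V(x)\subset\mathcal K$ for every $x\ne0$.

Define

$$I=\inf_{V\in\mathcal V}\mathcal I(V),\qquad \mathcal I(V)=\int_{\{V<1\}}\mathcal L(\nabla V(x))\,dx. \tag{2}$$

**Theorem 2 (exact asymptotics).** *Assume (N) and $d\ge2$.*

- *In the obstacle model, let $A_n=\{\zeta>n\}$.*
- *In the ballistic model, let $A_n=\{X_n/n\in O\}$, where $O$ is open, meets the segment $[0,v]$, and $v\notin\overline O$.*

*In both models $0<I<\infty$, and*

$$P(A_n)=\exp\big(-(I+o(1))\log^d n\big), \tag{3}$$

$$P_\omega(A_n)=\exp\Big(-n\exp\Big[-(1+o(1))\Big(\frac{d\log n}{I}\Big)^{1/d}\Big]\Big)\qquad\mathbb P\text{-a.s.} \tag{4}$$

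*In the ballistic model, (3) also holds for $P(\tau_1>n)$, in every direction $\ell$ with $\ell\cdot v>0$.*

Adding obstacles independently of the transition probabilities adds $|\log(1-p)|$ to $\mathcal L$. So, for a walk satisfying (T) and (N), the survival constant decreases to the slowdown constant as $p\downarrow0$.

### 1.4 Method and credit

To prove (1), we give the walk a family of escape routes made of blocks of increasing size. The best route costs no more than the average route, and the average involves many independent blocks. We use this twice: first to improve the estimate for one block by induction on its size, and then to escape to infinity. No local limit theorem is needed, which is why $d=2$ can be treated.

For the constant, we describe a trap by a superharmonic function. The main step builds a trap out of independent pieces. It uses the fact that the minimum of two superharmonic functions, belonging to two different environments, is superharmonic if each site takes the environment of the smaller function.

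Several ingredients come from earlier work. Controlling environment martingales by encounters of two walks goes back to [BoS, BZ, RS]. Averaging over escape directions appears in [B]. Tiling arguments and integral rate functions at volume order were developed for first passage percolation in [BGS, V]. The passage to $\partial^-V$ is the standard viscosity argument of [BaS]. The transfer from annealed to quenched bounds follows [GZ, S00].

Constants $c,C>0$ may change from line to line.

## 2. Crossing a block at bounded cost

Sections 2 and 3 concern the ballistic model. Relabel and reflect the axes so that $v_1=\|v\|$. Call $x_1$ the *level* of $x$, let $T_k$ be the hitting time of level $k$, and set

$$\pi(x)=(x_i-x_1v_i/v_1)_{2\le i\le d}\in\mathbb R^{d-1}.$$

We use the following facts from [SZ, S01, S02].

- In every direction $\ell$ with $\ell\cdot v>0$, there are almost surely infinitely many regeneration times, and $\max_{n\le\tau_1}\|X_n\|$ has an exponential moment.
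- The event $\mathcal N$ that the walk never goes below its starting level has probability $p_0>0$. Put $\hat P=P(\cdot\mid\mathcal N)$.
- Take $\ell=e_1$. The increments after $\tau_1$ are independent of the path up to $\tau_1$ and have law $\hat P$. The regeneration times cut the path into independent *pieces*, identically distributed from the second one on. Also $\hat E\tau_1<\infty$ and $v=\hat EX_{\tau_1}/\hat E\tau_1$.

In this section regeneration refers to $e_1$. The segment $X[T_k,T_{k+1}]$ lies in one of the first $k+1$ pieces. For $N\ge1$,

$$P(\text{one of the first }N+1\text{ pieces has diameter}>r)\le CNe^{-cr}. \tag{5}$$

By Donsker's theorem, under $P$ or $\hat P$, the process $t\mapsto\pi(X_{T_{\lfloor s^2t\rfloor}})/s$ converges to a centred Brownian motion. It is nondegenerate, because $X_{\tau_1}$ takes each of the values $e_1$ and $e_1+e_i$, $i\ge2$, with positive $\hat P$-probability.

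### 2.1 Two walks are seldom close

Let $X,Y$ be independent walks from $0$ in the same environment. Let $\Delta_k$ be the $\|\cdot\|$-distance between their first hitting points of level $k$.

**Lemma 3.** *For $r,N\ge1$, the annealed probability that $\#\{0\le k\le N:\Delta_k\le r\}>Cr^2N^{3/4}$ is at most $\exp(-cN^{1/8})$.*

*Proof.* Let $\mathcal G_k$ be generated by the environment below level $k$ and by both paths up to their hitting times of level $k$. The environment at levels $\ge k$ is independent of $\mathcal G_k$.

Fix a large integer $M$. A *stage of size $u$* starts at a level $j$ with $\Delta_j\ge u$. It succeeds if $\Delta_k>u/2$ for $j\le k\le j+M^2u^2$ and $\Delta_{j+M^2u^2}\ge Mu$. We claim that, for suitable integers $M$ and $u_0$, every stage of integer size $u\ge u_0$ succeeds with conditional probability at least $M^{-5/4}$ given $\mathcal G_j$.

Choose a signed coordinate in which the two starting points differ by at least $u$. First let the walks move in independent environments, and require that:

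- both satisfy $\mathcal N$;
- the change in this coordinate of the difference of their hitting points stays above $-u/2$ during the stage, and ends at or above $Mu$;
- during the stage, all segments between successive level hitting times have diameter at most $u^{1/3}$.

As $u\to\infty$, the probability of these requirements tends to

$$p_0^2\operatorname{Prob}\Big(\min_{[0,M^2]}\mathsf B>-\tfrac12,\ \mathsf B_{M^2}\ge M\Big)=p_0^2\operatorname{Prob}\big(\mathsf B_{M^2}\in[M,M+1]\big)\ge c/M.$$

Here $\mathsf B$ is a nondegenerate one-dimensional Brownian motion, and $c$ does not depend on $M$.

For large $u$, the requirements force the two paths, stopped at the end of the stage, to be disjoint. Indeed, a common point of segments $k$ and $k'$ would give $|k-k'|\le2u^{1/3}$, and hence $\Delta_k\le2u^{1/3}+2u^{2/3}<u/2$. Two disjoint paths at levels $\ge j$ have the same annealed probability in a common environment as in independent ones. This proves the claim.

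A *trial* started at level $j$ first requires $\Delta_{j+1}\ge u_0$, which has conditional probability at least $\kappa^{u_0+2}$. It then runs stages of sizes $u_0,Mu_0,M^2u_0,\dots$. It ends at the first level where a requirement fails, and the next trial starts there. The first trial starts at level $0$.

By the claim, each trial lasts more than $N$ levels with conditional probability at least $cN^{-5/8}$. So at most $N^{3/4}$ trials start by level $N$, except with probability $\exp(-cN^{1/8})$. Before a trial ends, $\Delta_k\le r$ is possible only at its first level and in stages of size less than $2r$. These account for at most $Cr^2$ levels. ∎

### 2.2 Concentration

Put $a=1/(40d)$.

**Lemma 4.** *Let $s\ge2$ be an integer. Let $f:\mathbb Z^d\to[0,1]$ satisfy $|f(x)-f(y)|\le5\|x-y\|/s$, with $f=1$ at levels $\ge2s^2$. Put $F(X)=\inf_n f(X_n)$. For each $\varepsilon>0$, uniformly in $f$ and $s$,*

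$$\mathbb P(|E_\omega F-EF|>\varepsilon)\le C_\varepsilon\exp(-s^{2a}).$$

*Proof.* We may take $s$ large. Set $N=3s^2$ and $r=\lceil s^{1/(4d+12)}\rceil$. Let $\mathcal F_k$ be generated by the environment below level $k$, and put

$$M_k=\mathbb E[E_\omega F\mid\mathcal F_k],\qquad \mu_k(x)=P_\omega(X_{T_k}=x),\qquad \nu_k=\sum_{\|x-y\|\le2r}\mu_k(x)\mu_k(y).$$

Both $\mu_k$ and $\nu_k$ are $\mathcal F_k$-measurable. By Lemma 3 and Markov's inequality,

$$\mathbb P\Big(\sum_{k<N}\nu_k>Cr^2s^{3/2}\Big)\le Ne^{-cs^{1/4}}. \tag{6}$$

Let $\oplus$ denote concatenation of paths, with the second path translated to the end of the first. For a finite path $\gamma$, set $\Phi(\gamma)=\hat EF(\gamma\oplus X)$. Inserting a path $\gamma'$ of diameter at most $r$ changes the range by Hausdorff distance at most $r$. For such $\gamma'$,

$$|\Phi(\gamma\oplus\gamma')-\Phi(\gamma)|\le5r/s. \tag{7}$$

Below, $\gamma$ ranges over the possible values of $X[0,T_k]$, and $\gamma'$ over the possible values of $X[0,\tau_1]$. For $x$ at level $k$, put

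$$w_x(\gamma')=p_0\,\mathbb E\big[P^x_\omega(X\text{ begins with }x+\gamma')\mid\mathcal F_{k+1}\big].$$

The first piece of the walk from $x$ equals $x+\gamma'$ exactly when the walk follows this path and then satisfies $\mathcal N$. The path ends at a new level $k'\ge k+1$. Its quenched probability is $\mathcal F_{k'}$-measurable, while the continuation uses only levels $\ge k'$. Hence $\sum_{\gamma'}w_x(\gamma')=1$ almost surely, and

$$M_{k+1}=\sum_x\ \sum_{\gamma\text{ ending at }x}P_\omega(\gamma)\sum_{\gamma'}w_x(\gamma')\Phi(\gamma\oplus\gamma').$$

Define

$$Z_{k,x}=\sum_{\gamma\text{ ending at }x}P_\omega(\gamma)\sum_{\operatorname{diam}\gamma'\le r}w_x(\gamma')\big[\Phi(\gamma\oplus\gamma')-\Phi(\gamma)\big].$$

Then

$$M_{k+1}=\sum_\gamma P_\omega(\gamma)\Phi(\gamma)+\sum_xZ_{k,x}+\mathcal E_k, \tag{8}$$

where $\mathcal E_k$ collects the terms with $\operatorname{diam}\gamma'>r$. The path from $T_k$ to the next regeneration time lies in one of the first $k+1$ pieces. So (5) gives $\mathbb E|\mathcal E_k|\le CNe^{-cr}$ for $k<N$.

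The first sum in (8) is $\mathcal F_k$-measurable, and it is constant when $k=0$. By (7), $|Z_{k,x}|\le5r\mu_k(x)/s$. Given $\mathcal F_k$, the variable $Z_{k,x}$ depends only on those $\omega_y$ with $y_1=k$ and $\|y-x\|\le r$.

Let $\bar Z_k=\sum_x(Z_{k,x}-\mathbb E[Z_{k,x}\mid\mathcal F_k])$. Changing one $\omega_y$ at level $k$ changes $\bar Z_k$ by at most $10r\mu_k(y+\Lambda_r)/s$. The squares of these bounds sum to at most $Cr^{d+1}s^{-2}\nu_k$. The bounded differences inequality gives

$$\mathbb E[e^{\lambda\bar Z_k}\mid\mathcal F_k]\le\exp(C\lambda^2r^{d+1}s^{-2}\nu_k),\qquad\lambda\in\mathbb R.$$

Outside the event in (6), $r^{d+1}s^{-2}\sum_k\nu_k\le Cs^{-1/4}$. The associated exponential supermartingale therefore gives

$$\mathbb P\Big(\Big|\sum_{k=1}^{N-1}\bar Z_k\Big|>\varepsilon/2\Big)\le CN\exp(-c_\varepsilon s^{1/4}).$$

Finally, $F=\min_{n\le T_N}f(X_n)$ unless the walk drops $s^2$ levels after $T_N$. Thus $\mathbb E|E_\omega F-M_N|\le CNe^{-cr}$, by (5). Using (8) with $k=0$ for $M_1$, we conclude that $E_\omega F-EF$ is the sum of three terms: $\sum_{k=1}^{N-1}\bar Z_k$, a term bounded by $10r/s$, and a term of $L^1$ norm at most $CN^2e^{-cr}$. Since $2a<1/(4d+12)$, the lemma follows. ∎

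### 2.3 Blocks

A *scale* is a number $s\in\{2,4,8,\dots\}$. For $t\in\mathbb Z$ and $y\in\mathbb R^{d-1}$, define the *gate*

$$G(t,y,s)=\{x\in\mathbb Z^d:x_1=t,\ \|\pi(x)-y\|\le s\}.$$

A *block* has a scale $s$, a level $t$, and centres $y,y'$ with $\|y-y'\|\le2s$. Its sites are

$$B=\{x\in\mathbb Z^d:t-s\le x_1<t+s^2,\ \|\pi(x)-y\|\le10s\}.$$

Its entry gate is $G(t,y,s)$ and its exit gate is $G(t+s^2,y',s)$. Its *cost* is

$$\xi=\max_{x\in G(t,y,s)}\xi^x,\qquad \xi^x=-\log P^x_\omega(\text{the first site outside }B\text{ is in the exit gate}).$$

The cost depends only on the environment in $B$. By ellipticity, $0\le\xi\le Cs^2$.

**Lemma 5.** *There is $C_0$ such that every block of scale $s$ satisfies $\mathbb P(\xi>C_0)\le C\exp(-s^a)$.*

*Proof.* Take $s$ large. Translate a given site of the entry gate to $0$, so that $t=0$, $\|y\|\le s$ and $\|y'\|\le3s$. Apply Lemma 4 to $f=\max(f_1,f_2)$, where

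$$f_1(x)=\Big(1-\frac{\|\pi(x)-x_1y'/s^2\|+(x_1)_-}{s}\Big)_+,\qquad f_2(x)=\min\big(1,(x_1/s^2-1)_+\big).$$

If $F>0$, the walk leaves $B$ through the exit gate. Hence $e^{-\xi^0}\ge E_\omega F$.

Suppose that $\|\pi(X_{T_k})-ky'/s^2\|\le s/4$ for all $k\le3s^2$, and that the first $3s^2+1$ pieces have diameter at most $\sqrt s$. Then $F\ge1/2$. By the invariance principle and (5), this event has probability bounded below, uniformly in $\|y'\|\le3s$. So $EF\ge c$.

Now use Lemma 4 with $\varepsilon=c/2$, and take a union bound over the entry gate. ∎

## 3. Escape routes

For a bounded random variable $\xi$ and $m>0$, write

$$[\xi]_m=m^{-1}\log\mathbb Ee^{m\xi}.$$

This is nondecreasing in $m$, and additive over independent variables.

### 3.1 Fans

A *fan* consists of:

- scales $2=s_1\le\dots\le s_J$, with $s_{j+1}\le2s_j$;
- integer levels $t_0,\dots,t_J$, with $t_j=t_{j-1}+s_j^2$;
- positive widths $D_0,\dots,D_J$, with $0\le D_j-D_{j-1}\le s_j$;
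- a slope $\vartheta\in\mathbb R^{d-1}$, with $\|\vartheta\|s_J\le1$.

For $z\in[0,1)^{d-1}$, put $y_j(z)=t_j\vartheta+D_jz$. *Lane $z$* is the sequence of blocks whose $j$th member has scale $s_j$, level $t_{j-1}$, and centres $y_{j-1}(z),y_j(z)$. Let $\xi_j(z)$ be the cost of that block, and put

$$\Xi_j=\int_{[0,1)^{d-1}}\xi_j(z)\,dz.$$

Each exit gate is contained in the next entry gate. So a walk started in the first gate of lane $z$ follows the lane to its last gate with probability at least $\exp(-\sum_j\xi_j(z))$. Some lane has total cost at most $\sum_j\Xi_j$.

**Lemma 6.** *For every set $\mathcal J$ of indices,*

$$\Big[\sum_{j\in\mathcal J}\Xi_j\Big]_m\le\sum_{j\in\mathcal J}\sup_z[\xi_j(z)]_{m_j},\qquad m_j=2m\Big(\frac{42s_j}{D_{j-1}}\Big)^{d-1}.$$

*Proof.* Since $s_{j+2}\le s_{j+1}^2$, blocks whose indices differ by at least two occupy disjoint sets of levels. Split the indices by parity and use Cauchy–Schwarz. This bounds the left side by $\sum_{j\in\mathcal J}[\Xi_j]_{2m}$.

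Fix $j$, and let $n=\max(1,\lfloor D_{j-1}/(21s_j)\rfloor)$, so that $n\ge D_{j-1}/(42s_j)$. The variable $\Xi_j$ is the average, over $u\in[0,1/n)^{d-1}$, of

$$n^{-(d-1)}\sum_{w\in\{0,\dots,n-1\}^{d-1}}\xi_j(u+w/n).$$

For fixed $u$ these blocks are disjoint. Independence, together with Jensen's inequality in $u$, gives $[\Xi_j]_{2m}\le\sup_z[\xi_j(z)]_{2m/n^{d-1}}$. ∎

### 3.2 Improving the block estimate

**Proposition 7.** *Let $b=a/4$. There are $A,\lambda>0$ such that every block of scale $s$ satisfies $[\xi]_{\lambda s^b}\le A$.*

*Proof.* By Lemma 5 and the bound $\xi\le Cs^2$, the means $\mathbb E\xi$ are uniformly bounded. Set $A=1+\max(C_0,\sup\mathbb E\xi)$.

We use induction on $s$. The induction step will work for $s>s_0$, with $s_0$ independent of $\lambda\in(0,1]$. For $s\le s_0$, Hoeffding's lemma gives $[\xi]_m\le\mathbb E\xi+Cms_0^4$. So the initial cases hold if we choose $\lambda$ small after choosing $s_0$.

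Let $s$ be large. Choose a power of two $n\in[100s^b,200s^b]$, and put $S=s/(8n)$ and $m=\lambda s^b$. Translate a given site of the entry gate to $0$, so that $\|y\|\le s$ and $\|y'\|\le3s$.

Build a fan with $t_0=4n$, $D_0=6n$ and $\vartheta=y'/s^2$ in two parts.

1. Use $3n$ blocks of each scale $2,4,\dots,S/2$, with $D_j-D_{j-1}=s_j$. Each scale $\sigma\le S$ then begins at level $n\sigma^2$, with width $3n\sigma$.
2. Use $64n^2-n$ blocks of scale $S$, keeping the width equal to $3nS=3s/8$.

The fan ends at level $s^2$. All its blocks lie in $B$. All its last gates lie in the exit gate of $B$, because $3s/8+S\le s$. The first gate of any lane can be reached from $0$ inside $B$ in $Cn$ steps. Hence $\xi^0\le Cn+\sum_j\Xi_j$.

There are at most $Cn^2$ indices $j$, and $D_{j-1}\ge3ns_j$. Apply Lemma 6 with parameter $2m$. The resulting parameters are at most $4m(14/n)^{d-1}\le\lambda$, so the induction hypothesis gives $[\xi^0]_{2m}\le Cn^2$. Summing over the entry gate,

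$$\mathbb Ee^{2m\xi}\le Cs^{d-1}\exp(Cs^{3b}),$$

with $C$ independent of $\lambda$.

Now use $e^u\le1+ue^u$, Cauchy–Schwarz and Lemma 5:

$$\mathbb Ee^{m\xi}\le e^{mC_0}+Cms^2\,\mathbb E[e^{m\xi};\xi>C_0]\le e^{mC_0}+m\,Cs^{d+2}\exp(Cs^{3b}-s^a/2).$$

Since $3b<a$, the last term is at most $m$ for $s>s_0$. Thus $\mathbb Ee^{m\xi}\le e^{m(C_0+1)}\le e^{mA}$. ∎

### 3.3 Escaping to infinity

**Proposition 8.** *Fix $\ell$ with $\ell\cdot v>0$. For every large integer $h$ there is a fan with $\vartheta=0$ and $t_0+D_0\le Ch$ that has the following properties.*

**(a)** *Its blocks and gates lie in $\{x\cdot\ell>0\}$. Its blocks of scale less than $2^k$ lie in $\Lambda_{L_kh}$, for an integer $L_k$ independent of $h$.*

**(b)** *For any site, the set of $z$ such that a block of lane $z$ contains that site has measure at most $1/2$.*

**(c)** *There are $c_1,C_1>0$, independent of $h$ and $k\ge1$, such that*

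$$\mathbb P\Big(\sum_{j:\,s_j\ge2^k}\Xi_j>C_1h\Big)\le\exp(-c_12^{bk/2}h^d).$$

**(d)** *Outside an event of probability $\exp(-ch^{d+1})$, the walk from every site of every last gate has quenched probability at least $1/2$ of never entering $\{x\cdot\ell\le h^2\}$.*

*Proof.* Let $\delta=b/(2d)$, and let $k_*$ be minimal with $4^{k_*}\ge h^{d+1}$. For $1\le k\le k_*$, use $\lceil h2^{-\delta k}\rceil$ blocks of scale $2^k$. Take $D_0=h$, $D_j-D_{j-1}=s_j$ and $t_0=\Gamma h$, where $\Gamma$ is a large integer.

Then $J\le Ch$ and $h^{d+1}\le t_J\le h^C$. Counting the blocks of the preceding scale, or using $D_0$ when $k=1$, gives

$$D_{j-1}/s_j\ge\tfrac12h2^{-\delta k}\ge c\sqrt h\qquad\text{when }s_j=2^k. \tag{9}$$

(a) By Cauchy–Schwarz, $D_j\le h+\sqrt{Jt_j}\le C\Gamma^{-1/2}t_j$. The sites of the $j$th block and of its gates satisfy $\|\pi(x)\|\le11D_{j-1}$ and $x_1\ge t_{j-1}-D_{j-1}$. For large $\Gamma$ they therefore satisfy $x\cdot\ell\ge cx_1>0$. The second assertion holds because there are at most $h$ indices of each scale.

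(b) A level meets blocks of at most two indices $j$. For each of them, the relevant set of $z$ has measure at most $(20s_j/D_{j-1})^{d-1}$. This tends to zero by (9).

(c) Apply Lemma 6 with $m=c\,2^{bk/2}h^{d-1}$. If $s_j=2^{k'}$ with $k'\ge k$, then (9) gives

$$m_j\le Cc\,2^{bk/2}2^{\delta(d-1)k'}\le\lambda s_j^b,$$

provided $c$ is small. By Proposition 7, $\big[\sum_{s_j\ge2^k}\Xi_j\big]_m\le AJ\le Ch$. The exponential Markov inequality proves (c).

(d) The last gates contain at most $h^C$ sites, all with $x\cdot\ell\ge ch^{d+1}$. From each of them, the annealed probability of entering $\{x\cdot\ell\le h^2\}$ is at most $C\exp(-ch^{d+1})$, by the exponential moment of the regeneration radius in direction $\ell$. Apply Markov's inequality and a union bound. ∎

**Proof of (1).** Use (c) with $k=1$, and (d). Outside an event of probability $Ce^{-ch^d}$, some lane costs at most $C_1h$ and the conclusion of (d) holds.

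The first gate of this lane can be reached in $Ch$ steps while keeping $X_n\cdot\ell>0$ for $n\ge1$: take a shortest path, and make the steps with positive $\ell$-component first. By (a) and (d),

$$P_\omega(X_n\cdot\ell>0\text{ for all }n\ge1)\ge\tfrac12\kappa^{Ch}e^{-C_1h}.$$

Rescaling $h$ proves (1). ∎

## 4. Traps are local

We now treat both models. Let $\operatorname{esc}_R$ be the quenched probability that the walk from $0$ visits $\Theta\cup\Lambda_R^c$ before its first return to $0$. It equals $1$ if $0\in\Theta$.

As $R\to\infty$, this decreases to a limit $\operatorname{esc}$, the probability of meeting an obstacle before returning, or of never returning. Write $\operatorname{esc}_R(x)$ and $\operatorname{esc}(x)$ for the same quantities centred at $x$.

**Lemma 9.** *For all $\varepsilon,A>0$ there is $K$ such that, for large $h$,*

$$\mathbb P(\operatorname{esc}<e^{-\varepsilon h}\operatorname{esc}_{Kh})\le e^{-Ah^d}.$$

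*Proof.* It suffices to prove this for integer $h$, with $\varepsilon$ replaced by one constant $C_2$ that does not depend on $A$. The general case follows by applying that statement at $\lfloor\varepsilon h/C_2\rfloor$, with a larger $A$.

We consider $n$ shells around $0$, each of which must be visited by a walk leaving $\Lambda_{Kh}$. By the strong Markov property, it is enough to find one shell with the following property: from each of its sites, with probability at least $e^{-C_2h}$, the walk meets an obstacle before $0$ or never visits $0$.

*Obstacle model.* Let $R_0=\max_{z\in\mathcal R}\|z\|$, and use the shells $\{3ih<\|x\|\le3ih+R_0\}$, $1\le i\le n$. Call a shell bad if one of its sites $x$ has no obstacle in $x+\Lambda_h$. For large $h$ these events are independent, and each has probability at most $e^{-ch^d}$.

Choose $n>A/c$. Then some shell is not bad, except with probability $e^{-Ah^d}$. From each site of that shell, a path of at most $dh$ steps reaches an obstacle and avoids $0$.

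*Ballistic model.* Take $\ell=e_1$. Choose $k$ and $n$ with $c_12^{bk/2}>A+1$ and $nc_1>A+1$. Use the shells $\{\|x\|=3iL_kh\}$, $1\le i\le n$. Attach to each of their sites a translate of the fan of Proposition 8.

Call a shell bad if one of its fans has $\sum_{s_j<2^k}\Xi_j>C_1h$. These events are independent, by (a). Each has probability at most $h^Ce^{-c_1h^d}$, by (c) applied to the full sum. So, outside an event of probability $e^{-Ah^d}$:

- some shell is not bad;
- all the fans satisfy $\sum_{s_j\ge2^k}\Xi_j\le C_1h$ and the conclusion of (d).

Take $x$ in a shell that is not bad. Costs are nonnegative, so by (b) the fan at $x$ has a lane that avoids $0$ and costs at most $4C_1h$. Since $d\ge2$, its first gate can be reached from $x$ in $Ch$ steps avoiding $0$. For large $h$, (d) shows that after the last gate the walk avoids $0$ forever with probability at least $1/2$. The resulting constant $C_2$ does not depend on $A$. ∎

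## 5. The cost of a trap

Assume (N) throughout this section.

**Proposition 10.**

**(i)** *For every $K$, $\ \liminf_{h\to\infty}-h^{-d}\log\mathbb P(\operatorname{esc}_{Kh}\le e^{-h})\ge I$.*

**(ii)** *For every $V\in\mathcal V$ there is $K$ such that $\ \limsup_{h\to\infty}-h^{-d}\log\mathbb P(\operatorname{esc}_{Kh}\le e^{-h})\le\mathcal I(V)$.*

### 5.1 Elementary facts

If $e^g$ is superharmonic, so is $e^{tg}$ for $t\in[0,1]$. Therefore

$$\mathcal L_{\alpha+\sqrt d\,|q'-tq|}(q')\le\mathcal L_\alpha(q). \tag{10}$$

In particular $\mathcal L$ is lower semicontinuous, so the integral in (2) is defined.

The set $\mathcal K$ is compact by ellipticity, and star-shaped about $0$ by convexity. Let $\mathbb B_r$ be the closed Euclidean ball of radius $r$ about $0$.

**Lemma 11.** *For each $t\in(0,1)$ there are $\beta,c_2,p_1>0$ such that, for all $q\in t\mathcal K+\mathbb B_{2\beta}$,*

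$$\mathbb P\Big(0\notin\Theta,\ \sum_z\omega_0(z)e^{q\cdot z}\le1-c_2|q|\Big)\ge p_1.$$

*Proof.* By compactness, it suffices to prove such a bound near each point of $t\mathcal K$.

By (N) and compactness of the sphere, there is $c>0$ such that $\mathbb P(0\notin\Theta,\ u\cdot\sum_z z\omega_0(z)<-c)\ge c$ for all unit vectors $u$. Taylor expansion gives the bound near $0$.

If $q\in t\mathcal K\setminus\{0\}$, choose $w\in\mathcal S$ with $\sum_zw(z)e^{q\cdot z/t}\le1$. Strict convexity gives $\sum_zw(z)e^{q\cdot z}<1$. This inequality persists in a neighbourhood of $(q,w)$. ∎

It follows that $I<\infty$. Indeed, $V(x)=\min(1,\beta|x|)$ belongs to $\mathcal V$, and the choice $g(y)=q\cdot y$ gives $\mathcal L(q)\le\log(1/p_1)$ on $\mathbb B_\beta$.

### 5.2 Proof of Proposition 10(i)

Let $I'$ be the liminf in (i). Assume that it is finite, and restrict $h$ to a sequence realizing it. On the event $\{\operatorname{esc}_{Kh}\le e^{-h}\}$, put

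$$u(x)=e^{-h}+P^x_\omega(X\text{ hits }\Theta\cup\Lambda_{Kh}^c\text{ before }0),\qquad V_h=h+\log u,$$

where the hitting times include time zero. Then $V_h(0)=0$ and $0\le V_h\le h+\log2$. Also $V_h\ge h$ on $\Theta\cup\Lambda_{Kh}^c$.

The function $u$ is superharmonic off $0$, and $\sum_z\omega_0(z)u(z)\le2u(0)$. So $V_h$ changes by at most $\log(2/\kappa)$ across each edge.

Interpolate $V_h$ multilinearly, and set $\bar V_h(x)=V_h(hx)/h$. These functions lie in a fixed compact set for the uniform norm. Pass to a subsequence along which their conditional laws converge, and choose $V$ in the support of the limit. For every $\varepsilon'>0$, along this subsequence,

$$\mathbb P\big(\operatorname{esc}_{Kh}\le e^{-h},\ \sup|\bar V_h-V|<\varepsilon'\big)\ge e^{-(I'+o(1))h^d}. \tag{11}$$

**The limit belongs to $\mathcal V$.** Choose environments along which $\bar V_h\to V$, with $\omega_y\in\mathcal S$ for all $y\notin\Theta$. Clearly $V$ is Lipschitz with values in $[0,1]$, $V(0)=0$, and $V=1$ outside $[-K,K]^d$.

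From any site $x$, there is a path to $0$ with steps in $\mathcal R$ on which $u\le u(x)$. Suppose not. Since $u$ takes finitely many values, it has a minimum on the set reachable from $x$ by such steps. By superharmonicity, all nearest neighbours of a minimum point are again minimum points. So $0$ is reachable, a contradiction. Rescaling these paths shows that the sets $\{V<a\}$ are connected.

Let $\phi$ touch $V$ from below at $x\ne0$. If $V(x)=1$, then $\nabla\phi(x)=0\in\mathcal K$. Otherwise, the lattice function

$$y\mapsto V_h(y)-h\phi(y/h)+h|y/h-x|^2$$

has a minimizer $y_h$, over $y/h$ in a fixed small ball about $x$, with $y_h/h\to x$. For large $h$ we have $y_h\ne0$, and $y_h\notin\Theta$ because $V_h(y_h)<h$. Moreover,

$$V_h(y_h+z)-V_h(y_h)\ge\nabla\phi(x)\cdot z-o(1),\qquad z\in\mathcal R.$$

Superharmonicity at $y_h$ gives $\nabla\phi(x)\in\mathcal K$.

**Its cost is at most $I'$.** Fix $N,\varepsilon>0$ and put $\varphi=\min(\mathcal L(\nabla V),N)$. Let $x\in\{V<1\}\setminus\{0\}$ be a differentiability point of $V$ and a Lebesgue point of $\varphi$. Choose $\alpha(x)>0$ with $\mathcal L_{\alpha(x)}(\nabla V(x))\ge\varphi(x)-\varepsilon$.

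Every sufficiently small closed cube $Q$ centred at $x$ lies in $\{V<1\}\setminus\{0\}$ and satisfies

$$\operatorname{osc}_{y\in Q}\big(V(y)-\nabla V(x)\cdot y\big)\le\tfrac12\alpha(x)\operatorname{side}(Q),\qquad \int_Q\varphi\le(\varphi(x)+\varepsilon)|Q|.$$

By Vitali's theorem, finitely many disjoint such cubes, with centres $x_Q$, cover $\{V<1\}$ up to measure $\varepsilon$. In each $hQ$ choose a lattice cube $B_Q$ of side $\lfloor h\operatorname{side}(Q)\rfloor$.

For small $\varepsilon'$ and large $h$, the event in (11) implies every event $\mathcal A(B_Q,\nabla V(x_Q),\alpha(x_Q))$, with $g=V_h$. These events are independent. Hence

$$I'\ge\sum_Q|Q|(\varphi(x_Q)-\varepsilon)\ge\int_{\{V<1\}}\varphi-\big(N+2(2K)^d\big)\varepsilon.$$

Let $\varepsilon\to0$ and then $N\to\infty$. This gives $I'\ge\mathcal I(V)\ge I$. ∎

### 5.3 Removing critical points

The estimate in Lemma 11 gives no margin at $q=0$. We therefore approximate $V$ by a function whose slopes stay away from zero.

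**Lemma 12.** *Let $V\in\mathcal V$, $t\in(0,1)$, and $K,\varepsilon,\beta,\eta,\alpha>0$. There are a Lipschitz function $W$, a vector field $q(\cdot)$, and $c_3,C_3>0$ with the following properties.*

**(W1)** *$|W-tV|\le\varepsilon$ on $[-2K,2K]^d$.*

**(W2)** *$W(x+z)\le W(x)+q(x)\cdot z+C_3|z|^2$ for all $x,z$. If $|x|\ge\eta$, then $q(x)\in t\mathcal K+\mathbb B_\beta$ and $|q(x)|\ge c_3$.*

**(W3)** *At all $x\in[-K,K]^d$ outside a set of measure $\eta$, both $V$ and $W$ are differentiable, every coordinate of $\nabla W(x)$ is nonzero, and $\nabla W(x)$ is within distance $\alpha$ of the segment $[0,\nabla V(x)]$.*

*Proof.* For a Lipschitz function $f$, consider the inf-convolution

$$f^\rho(x)=\min_y\big[f(y)+|x-y|^2/(2\rho)\big].$$

If $y$ is a minimizer and $q=(x-y)/\rho$, then $q\in\partial^-f(y)$, $|q|\le\operatorname{Lip}f$, and

$$f^\rho(x+z)\le f^\rho(x)+q\cdot z+|z|^2/(2\rho). \tag{12}$$

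As $\rho\to0$, $f^\rho\to f$ uniformly, and $q\to\nabla f(x)$ wherever $f$ is differentiable. To see the latter, note that the expression being minimized equals $f(x)+\rho(|q|^2/2-\nabla f(x)\cdot q+o(1))$, uniformly for bounded $q$.

First put $U=(tV)^\rho$. For small $\rho$ and $|x|\ge\eta/2$, the vector $q$ in (12) belongs to $t\mathcal K$.

Next, for $c>0$, put

$$U_c(x)=\inf_\gamma\max_s\,[U(\gamma(s))+cs],$$

where $\gamma$ ranges over polygonal paths from $x$ to $0$, parametrized by arclength. Then $U_c\ge U$. Prepending a segment to a path gives

$$U_c(x+z)\le\max\Big(\max_{[x,x+z]}U,\ U_c(x)\Big)+c|z|. \tag{13}$$

So the functions $U_c$, $c\le1$, are uniformly Lipschitz. Since $U\le tV$ and the open sets $\{V<a\}$ are connected, $\lim_{c\downarrow0}U_c\le tV$. Thus $U_c$ is uniformly close to $tV$ on any given box, for small $\rho$ and $c$.

By (12) and (13),

$$U_c(x+z)-U_c(x)\le(q\cdot z)_++c|z|+|z|^2/(2\rho).$$

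Comparing support functions gives

$$\partial^-U_c(x)\subset[0,q]+\mathbb B_c,\qquad \nabla U_c\in[0,\nabla U]+\mathbb B_c\quad\text{almost everywhere}.$$

For $0<r<|x|$, every path from $x$ to $0$ meets the sphere of radius $r$ about $x$, after travelling a distance at least $r$. Hence $\min_{|z|=r}U_c(x+z)\le U_c(x)-cr$. So every element of $\partial^-U_c(x)$ has norm at least $c$ when $x\ne0$.

Finally put $W(x)=(U_c)^{\rho'}(x)+w\cdot x$, where $|w|\le c/2$. By Fubini's theorem, we can choose $w$ so that all coordinates of $\nabla W$ are nonzero almost everywhere. Choose $\rho$, then $c$, then $\rho'$ small enough. The properties of inf-convolution give (W1)–(W3), with $c_3=c/2$. ∎

By (W2), $W(x)-C_3|x|^2$ is concave. Therefore $q(x')\to\nabla W(x)$ as $x'\to x$, at every differentiability point $x$ of $W$.

### 5.4 Proof of Proposition 10(ii)

Assume $\mathcal I(V)<\infty$, and choose $K$ with $\{V<1\}\subset[-K,K]^d$. In this proof $C$ depends only on $K$ and $d$.

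Fix $\varepsilon\in(0,1/10)$ and $t=1-\varepsilon$, and take $\beta,c_2,p_1$ from Lemma 11. Next choose $\eta>0$ small in terms of these quantities and $V$; the requirements appear in Steps 4 and 5. Put $\alpha=\eta\beta/(8d)$, and take $W$ from Lemma 12.

**Step 1: cubes.** By Vitali's theorem, there are finitely many disjoint closed cubes $Q\subset\{V<1,\ |x|>\eta\}$ that cover $\{V<1\}$ up to measure $C\eta$ and have the following properties. Their centres $x_Q$ satisfy (W3), and, with $q_Q=\nabla W(x_Q)$,

$$\sup_{x\in Q}|q(x)-q_Q|\le\min\Big(\alpha,\tfrac12\min_k|q_Q\cdot e_k|\Big), \tag{14}$$

$$|Q|\,\mathcal L(\nabla V(x_Q))\le\int_Q\mathcal L(\nabla V)+\varepsilon|Q|.$$

**Step 2: tiles.** By (10) and (W3), there are arbitrarily large integers $m_Q$ such that a lattice cube $B$ of side $m_Q$ satisfies

$$\mathbb P\big(\mathcal A(B,q_Q,(1+\sqrt d)\alpha)\big)\ge\exp\big(-[\mathcal L(\nabla V(x_Q))+\varepsilon]m_Q^d\big).$$

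Fix such integers, large enough for Step 3, and let $H\to\infty$. Pack each $HQ$ with disjoint lattice cubes of side $m_Q$, called *tiles*, leaving $o(H^d)$ sites uncovered. Let $\mathcal G$ be the event that the displayed event occurs in every tile. By independence, for large $H$,

$$\mathbb P(\mathcal G)\ge\exp\big(-(\mathcal I(V)+C\varepsilon)H^d\big). \tag{15}$$

Write $W_H(y)=HW(y/H)$. On $\mathcal G$, each tile $B$ of side $m$ has a function $g_B$ as in the definition of $\mathcal A$. By (14), the oscillation of $g_B-W_H$ on $B$ is at most $(1+2\sqrt d)\alpha m$. Add a constant to $g_B$ so that

$$0<g_B-W_H<4d\alpha m\quad\text{on }B. \tag{16}$$

**Step 3: a function for the gaps.** Let $\psi:\mathbb R\to[0,1]$ be smooth, zero outside $[\eta,1-\eta]$, equal to one on $[2\eta,1-2\eta]$, and such that $|\psi'|\le2/\eta$. On a tile $B=y^0+\{1,\dots,m\}^d$, put

$$\chi(y)=4d\alpha m\min_k\psi\big((y_k-y^0_k)/m\big).$$

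Put $\chi=0$ off the tiles, and let $F=W_H+\chi$. The *core* of a tile is the set where $\chi=4d\alpha m$. We take all $\eta m_Q$ much larger than the step range, so $\chi$ vanishes near the boundaries of the tiles.

Let $|y|\ge\eta H$. Use (W2) and, if $y$ is in a tile, an index $k$ attaining the minimum in $\chi(y)$. This gives

$$F(y+z)-F(y)\le q_y\cdot z+O\big(H^{-1}+(\min_Qm_Q)^{-1}\big),\qquad z\in\mathcal R. \tag{17}$$

Here $q_y=q(y/H)$ off the tiles. In a tile, $q_y=q(y/H)+\sigma e_k$ with $|\sigma|\le8d\alpha/\eta=\beta$. In both cases $q_y\in t\mathcal K+\mathbb B_{2\beta}$.

Since $d\ge2$, adding $\sigma e_k$ leaves some coordinate unchanged. So (14) and (W2) give $|q_y|\ge c_4>0$. Neither $c_4$ nor the constant in (17) depends on $H$ or on the $m_Q$.

Set $q_y=0$ when $|y|<\eta H$. Call a site $y$ *adapted* if

$$y\notin\Theta\quad\text{and}\quad\sum_z\omega_y(z)e^{q_y\cdot z}\le1-c_2|q_y|.$$

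Each site is adapted with probability at least $p_1$. If the $m_Q$ and $H$ are large, (17) shows that $e^F$ is superharmonic at every adapted site with $|y|\ge\eta H$.

**Step 4: gluing.** Put

$$\mathcal D=\{y\in\mathbb Z^d:V(y/H)\le1-\varepsilon\},\qquad Z=\{y\in\mathbb Z^d:|y|<\eta H\}.$$

For $\omega\in\mathcal G$, define $\tilde V=\min(F,g_B)$ on each tile $B$, and $\tilde V=F$ elsewhere. Let $S=\{y\in\mathcal D:\tilde V(y)=F(y)\}$.

By (16), $S$ is contained in the deterministic set $S_0$ of sites of $\mathcal D$ outside the cores. The set $\{V\le1-\varepsilon\}\setminus\bigcup_Q\operatorname{int}Q$ is compact and has measure at most $C\eta$. Each core fills all but a fraction $C\eta$ of its tile. So $|S_0|\le C\eta H^d$ for large $H$.

Replace the environment at the sites of $S$ by adapted values. In the new environment, $\mathcal D$ has no obstacles and $e^{\tilde V}$ is superharmonic at every $y\in\mathcal D\setminus Z$:

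- If $y\in S$, then $\tilde V(y)=F(y)$, the site is adapted, and $\tilde V\le F$ everywhere.
- If $y\notin S$, then $\tilde V(y)=g_B(y)<F(y)$ for some tile $B$. By (16), $\chi(y)>0$, so $y+\mathcal R\subset B$. The environment at $y$ is unchanged, and $\tilde V\le g_B$ on $B$.

To bound the price of this replacement, select each site of $S_0$ with an independent fair coin, and resample the selected sites. The result again has law $\mathbb P$. Given $\omega\in\mathcal G$, with probability at least $(p_1/2)^{|S_0|}$ the selected set is exactly $S$ and all new values are adapted.

The constant $p_1$ was fixed before $\eta$. We may therefore choose $\eta$ so that

$$(p_1/2)^{|S_0|}\ge e^{-\varepsilon H^d}. \tag{18}$$

**Step 5: depth.** For large $H$, we have $|\tilde V(y)-HV(y/H)|\le3\varepsilon H$ on $\Lambda_{2KH}$. If $\eta$ is small, then $Z\subset\mathcal D$, and $\tilde V\le4\varepsilon H$ within one step of $Z$. At the first site outside $\mathcal D$, we have $\tilde V\ge(1-4\varepsilon)H$.

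By optional stopping in the new environment, a walk started within one step of $Z$ leaves $\mathcal D$ before hitting $Z$ with probability at most $e^{-(1-8\varepsilon)H}$.

From $y\in Z$, the walk follows a shortest path to $0$ with probability at least $\kappa^{d\eta H}$. So the expected number of visits to $y$ during an excursion from $0$ is at most $\kappa^{-d\eta H}$. Decomposing at the last visit to $Z$ before leaving $\mathcal D$, we obtain, for small $\eta$ and large $H$,

$$\operatorname{esc}_{KH}\le|Z|\,\kappa^{-d\eta H}e^{-(1-8\varepsilon)H}\le e^{-(1-9\varepsilon)H}.$$

Take $h=(1-9\varepsilon)H$, so that $KH\le10Kh$. By (15) and (18),

$$\limsup_{h\to\infty}-h^{-d}\log\mathbb P(\operatorname{esc}_{10Kh}\le e^{-h})\le\frac{\mathcal I(V)+C\varepsilon}{(1-9\varepsilon)^d}.$$

Let $\varepsilon\to0$. ∎

**Corollary 13.** *In either model, under (N), we have $0<I<\infty$ and*

$$\mathbb P(\operatorname{esc}\le e^{-h})=e^{-(I+o(1))h^d}.$$

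*Proof.* The lower bound follows from $\operatorname{esc}\le\operatorname{esc}_{Kh}$ and Proposition 10(ii).

For the upper bound, use Lemma 9 with $A>I$. Outside its exceptional event, $\operatorname{esc}\le e^{-h}$ implies $\operatorname{esc}_{Kh}\le e^{-(1-\varepsilon)h}$. Apply Proposition 10(i), and let $\varepsilon\to0$.

In the ballistic model, $I>0$ follows from (1). In the obstacle model, ellipticity shows that $\operatorname{esc}\le e^{-h}$ forces $\Lambda_{ch}$ to be free of obstacles. This also gives $I>0$. ∎

## 6. From traps to survival and slowdown

### 6.1 Annealed upper bounds

Suppose that $\mathbb P(\operatorname{esc}\le e^{-h})\le e^{-(I_*+o(1))h^d}$, with $I_*>0$. In the ballistic model this holds for some $I_*$, by (1). Under (N), it holds in both models with $I_*=I$.

Fix $\delta\in(0,1)$ and let $R=\log^{d+1}n$. Let $S$ be the minimum of $\zeta$ and the exit time from $\Lambda_R$, where $\zeta=\infty$ in the ballistic model.

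The expected number of visits to $x$ before $\zeta$ is at most $C/\operatorname{esc}(x)$. If $\operatorname{esc}(x)\ge n^{\delta-1}$ throughout $\Lambda_R$, then $\max_xE^x_\omega S\le CR^dn^{1-\delta}$. The Markov property then gives $P_\omega(S>n)\le\exp(-n^{\delta/2})$ for large $n$. Taking a union bound over $\Lambda_R$ and letting $\delta\to0$, we get

$$P(S>n)\le\exp\big(-(I_*+o(1))\log^d n\big). \tag{19}$$

*Survival.* A walk leaving $\Lambda_R$ visits at least $cR$ new sites. At each first visit it is killed with annealed conditional probability $pr_*$. So $P(\zeta>n)\le P(S>n)+e^{-cR}$.

*Regeneration.* The exponential moment of the regeneration radius gives $P(\tau_1>n)\le P(S>n)+Ce^{-cR}$.

Thus both probabilities obey the bound in (19).

*Slowdown.* Use the pieces in direction $e_1$. By the bound just proved and $\hat P\le P/p_0$, the first $n+1$ pieces all last at most $n^{1-\delta}$, except with probability

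$$\exp\big(-(I_*(1-\delta)^d+o(1))\log^d n\big).$$

Let $Y_i$ be the displacement of the $i$th piece minus $v$ times its duration. For $i\ge2$ these variables are i.i.d. and centred, with finite variance. Replace $Y_i$ by zero if the duration exceeds $n^{1-\delta}$. The truncated variables have mean $o(1)$ and norm at most $2n^{1-\delta}$.

By Bernstein's inequality, their first $n$ partial sums all have norm at most $\varepsilon n/2$, except with probability $Cn\exp(-c_\varepsilon n^\delta)$. The first piece and the unfinished piece contribute $O(n^{1-\delta})$ to $X_n-nv$. Letting $\delta\to0$,

$$P(|X_n-nv|>\varepsilon n)\le\exp\big(-(I_*+o(1))\log^d n\big). \tag{20}$$

This completes the proof of Theorem 1, and proves the annealed upper bounds in Theorem 2.

### 6.2 Annealed lower bounds

Given $\varepsilon>0$, Proposition 10(ii) supplies $K$ such that, with $R=K\log n$ and $n$ large,

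$$\mathbb P(\operatorname{esc}_R\le1/n)\ge\exp(-(I+\varepsilon)\log^d n).$$

On this event, with probability at least $(1-1/n)^n$, the walk returns to $0$ at least $n$ times before meeting an obstacle or leaving $\Lambda_R$. This proves the lower bounds for $\zeta$ and $\tau_1$.

For slowdown, choose $\varrho\in(0,1)$ with $\varrho v\in O$. Keep the walk in $\Lambda_R$ until time $\lfloor(1-\varrho)n\rfloor$. Then force steps $e_1$ until it reaches level $\lfloor R\rfloor+1$, at a cost of a factor $n^{-C}$.

The environment from that level on is independent of everything used so far. With annealed probability $p_0-o(1)$, the walk now satisfies $\mathcal N$ and moves by $\varrho nv+o(n)$ in the remaining time. Since $d\ge2$, the polynomial factor is negligible. This proves (3).

### 6.3 Quenched bounds

Put $h_n=(d\log n/I)^{1/d}$, and fix $\delta\in(0,1)$.

**Upper bound.** Let $N$ be a power of two, and put $m=\lceil e^{(1+\delta)h_N}\rceil$. Fix a small $\varepsilon>0$. In the obstacle model, call a time interval of length $m$ *bad* if the walk survives it. In the ballistic model, call it bad if its displacement differs from $mv$ by more than $\varepsilon m$.

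By Section 6.1, the first interval is bad with annealed probability at most $N^{-d(1+\delta)}$, for large $N$. Apply Markov's inequality, a union bound and Borel–Cantelli. Almost surely, for all large dyadic $N$, the quenched probability of a bad interval is at most $\varepsilon$ from every site reachable from $0$ in at most $N$ steps.

Let $N/2<n\le N$. By the Markov property, the number of bad intervals among the first $\lfloor n/m\rfloor$ is dominated by a binomial variable with success probability $\varepsilon$.

The event $A_n$ requires more than $2\varepsilon n/m$ bad intervals. This is clear for survival. For slowdown, fewer would give $|X_n-nv|\le6\varepsilon n$, which excludes $A_n$ when $\varepsilon$ is small. Chernoff's bound gives

$$P_\omega(A_n)\le e^{-cn/m}\le\exp\big(-ne^{-(1+2\delta)h_n}\big)$$

for large $n$.

**Lower bound.** Put $h=(1-\delta)h_n$. By Proposition 10(ii), for some $K$ and all large $n$,

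$$\mathbb P(\operatorname{esc}_{Kh}\le e^{-h})\ge n^{-d(1-\delta)}.$$

The box $\Lambda_{n^{1-\delta/2}}$ contains $n^{d(1-\delta/2)-o(1)}$ disjoint translates of $\Lambda_{Kh}$. By independence and Borel–Cantelli, almost surely for all large $n$ it contains a site $x$ with $\operatorname{esc}_{Kh}(x)\le e^{-h}$.

Let the walk go to $x$ along a shortest path without being killed. Then let it make $n$ returns to $x$ without meeting an obstacle or leaving $x+\Lambda_{Kh}$. This has probability at least

$$\exp(-Cn^{1-\delta/2})(1-e^{-h})^n\ge\exp(-3ne^{-h}),$$

provided the walk can survive the approach at a cost of a constant factor per step. That is so in the ballistic model, and for soft obstacles, $r_*<1$, which is the setting of [GPV]. **In the obstacle model, the quenched statement (4) is asserted for $r_*<1$.** For $r_*=1$ the origin may be enclosed by obstacles, and only the upper bound in (4) is claimed. All annealed statements hold for every $r_*\in(0,1]$.

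For slowdown, hold the walk in the trap only until time $\lfloor(1-\varrho)n\rfloor$. By (20), Markov's inequality and Borel–Cantelli, the following holds almost surely for all large $n$. From every site of $\Lambda_n$, with quenched probability at least $1/2$, the displacement during the remaining time is within $\varepsilon n$ of $\varrho nv$. For small $\varepsilon$ this gives $P_\omega(A_n)\ge\frac12\exp(-3ne^{-h})$.

Letting $\delta\to0$ along a sequence proves (4), and completes the proof of Theorem 2. ∎
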